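\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A_{\mathrm{fin}}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Wc}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\bq}{\mathbf q}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
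\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title[Central $L$-values and rational points]{Central $L$-values in weight four and rational points on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rational points on modular curves force central zeros of $L$-functions attached to newforms of weight $4$. Such a point comes from a $\Q$-curve $E$. If $j(E)$ is not integral and $f$ is a newform of weight $4$ on the curve, then $L(f\otimes E\otimes E,3)=0$, subject to a condition on local signs and up to finitely many points. For square-free levels we obtain a version with quadratic twists, which has no exceptional points once $j(E)$ is non-integral at an odd prime. This yields infinite families of $L$-functions of degree $6$ and sign $+1$ that vanish at the center. The proof applies Hilbert reciprocity to the images of $E$ under its own modular parametrizations. We end with numerical examples and some open questions.
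\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Motivation and previous work}

Let $f$ be a newform of weight $2k$ and square-free level. Building on \cite{egkr}, Males, Mono, Rolen and Wagner \cite{mmrw} detect the vanishing of $L(f\otimes\chi_D,k)$ by finite sums over binary quadratic forms. Dombrowsky \cite{dom} treats more general odd levels. The examples in \cite{mmrw} are three newforms of weight $4$, of levels $7$, $15$ and $22$. Each has twists that vanish at the center although their sign is $+1$. The last question of that paper asks for a geometric or arithmetic witness of such vanishing.

Recent progress mostly concerns non-vanishing. Examples are the announced proof of Goldfeld's conjecture for elliptic curves \cite{oai} and Jin's work in level one \cite{jin}. In weight $2$ there is also a supply of zeros. A rational point of infinite order forces the central value to vanish \cite{cw,kato}, and such points can be written down in families \cite{gm}. This breaks down in higher weight, because Abel--Jacobi classes in the motive of $f$ are constant in algebraic families. The zeros found in \cite{mmrw} appear to be accidents of the kind modelled in \cite{ckrs}.

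Families reappear after a twist by the motive of a varying elliptic curve. A point of a modular curve, with underlying curve $E$, gives an extension between $\Sym^{2k-2}H^1(E)$ and the motive of cusp forms of weight $2k$, see Brown and Fonseca \cite{bf}. At CM points one recovers the generalized Heegner cycles of \cite{bdp}. If the point is rational and the $f$-part of the extension is non-trivial, then the Beilinson--Bloch--Kato conjecture predicts
\begin{equation}\label{eq:prediction}
L\big(f\otimes\Sym^{2k-2}E,\,2k-1\big)=0,
\end{equation}
whatever the sign. The required implication is known for many conjugate self-dual motives over CM fields. For self-dual motives, Peng \cite{peng} reduces cases of it to a further conjecture. Similar zeros of symmetric cube $L$-functions are studied numerically in \cite{bst,ss}.

In this paper we treat weight $4$, on arbitrary modular curves.

\subsection{Previous work: discussion and example}

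In weight $4$, the $L$-function in \eqref{eq:prediction} is a factor of a triple product $L$-function. By Harris and Kudla \cite{hk}, the central value of the latter is governed by the Petersson products of $f$ with products of two forms of weight $2$. So the prediction becomes an identity between Fourier coefficients.

For instance, let $E$ be the curve of conductor $26$ with a rational point of order $7$, and let $g=\sum a(n)q^n$ be its newform. The trace of $g(z)g(7z)$ to level $7$ is a multiple of the level $7$ form of \cite{mmrw}. The multiple is
\[
\frac{a(6)}{13}+\frac{a(19)+a(12)a(2)+a(5)a(3)}{26}=\frac{-3}{13}+\frac{6-3+3}{26}=0 .
\]
For the other isogeny class of conductor $26$, the same expression equals $-2/13$. In both cases every local sign is $+1$.

The closest earlier results are the reciprocity laws for diagonal classes of Darmon and Rotger \cite{dr} and of Bertolini, Seveso and Venerucci \cite{bsv}. They relate such central values to Galois cohomology, through Hida families at a prime that is ordinary for all three forms. Our Brauer class in Section \ref{sec:global} is modelled on these classes and on Kato's symbols of Siegel units \cite{kato}. It is built from the self-points of Delaunay and Wuthrich \cite{dw,wu}, arranged into measures as Heegner points are in \cite{bd}. We compute its local invariants directly, in the spirit of Kato's explicit reciprocity law. This needs no ordinarity and works at every prime.

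\subsection{Main results}

A \emph{$\Q$-curve} is an elliptic curve $E$ over $\Qb$ that is isogenous to all its Galois conjugates. Every elliptic curve over $\Q$ is one. If $E$ has no CM, it is a factor of the abelian variety of a newform $g$ of weight $2$, possibly with character. For a newform $f$ of weight $4$ and trivial character, we write
\begin{equation}\label{eq:factor}
L(f\otimes E\otimes E,s)\coloneqq L(f\otimes g\otimes\overline g,s)=L(f,s-1)\,L(f\otimes\Sym^2E,s).
\end{equation}
The last factor is the Rankin--Selberg convolution of $f$ with the adjoint lift \cite{gj} of $g$. It is entire, of degree $6$, with center $s=3$. We denote the local signs of \eqref{eq:factor} by $\varepsilon_v(f,E)$.

Let $N$ be square-free, and let $X_0^*(N)$ be the quotient of $X_0(N)$ by all Atkin--Lehner involutions $W_d$. A rational point of $X_0^*(N)$ that is neither a cusp nor a CM point lifts to a pair $(E,C)$ with
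\[
(E,C)^\sigma=W_{d(\sigma)}(E,C),\qquad \sigma\in G_\Q .
\]
If $f$ has level $N$, then $\sigma\mapsto (f|W_{d(\sigma)})/f$ is a character of order at most $2$. We call it $\chi_D$. It is trivial if $(E,C)$ is rational, or if $f$ is fixed by all $W_d$.

\begin{thm}\label{thm:main}
Let $N$ be square-free and let $f\in S_4(N)$ be a newform. Let $(E,C)$ represent a rational point of $X_0^*(N)$ such that $j(E)$ is not integral over $\Z[\frac12]$. Suppose that $\varepsilon_\ell(f\otimes\chi_D,E)=-1$ for at most one prime $\ell\mid N$. Then
\[
L(f\otimes\chi_D,2)\;L\big(f\otimes\chi_D\otimes\Sym^2E,3\big)=0 .
\]
\end{thm}

\begin{cor}\label{cor:infinite}
Let $N$ be square-free with $X_0^*(N)(\Q)$ infinite. Let $f\in S_4(N)$ be a newform that is fixed by all $W_d$ and satisfies $L(f,2)\ne0$. Then, for infinitely many isogeny classes of $\Q$-curves $E$ without CM, the function $L(f\otimes\Sym^2E,s)$ has sign $+1$ and vanishes to order at least $2$ at $s=3$.
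\end{cor}

\begin{rmks}\
\begin{enumerate}
\item The sign condition in Theorem \ref{thm:main} is automatic if $N$ is prime. It also holds if $N$ is coprime to the level of $g$, and then all local signs are $+1$.
\item Corollary \ref{cor:infinite} applies to all three examples of \cite{mmrw}, see Section \ref{sec:examples}.
\item We do not prove that infinitely many values $L(f\otimes\chi_D,2)$ of sign $+1$ vanish, and we do not prove \eqref{eq:prediction} in weights above $4$.
\end{enumerate}
\end{rmks}

The same holds on every modular curve, up to finitely many points. Let $\pi_f$ be the representation of $\GL_2(\A)$ generated by $f$.

\begin{thm}\label{thm:general}
Let $U\subset\PGL_2(\A)$ be a compact open subgroup with modular curve $X_U$. Let $f$ be a newform of weight $4$ and trivial character with $\pi_f^U\ne0$. Then the following holds for all but finitely many points of $X_U(\Q)$ whose underlying $\Q$-curve $E$ has non-integral $j$-invariant. If $\varepsilon_\ell(f,E)=-1$ for at most one prime $\ell$, then $L(f\otimes E\otimes E,3)=0$.
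\end{thm}

Both theorems follow from the vanishing of a $p$-adic Eichler integral. Let $y=(E,\alpha)$ be a $\Q$-curve with a basis of its adelic Tate module, and let $H\subset\PGL_2(\A)$ be the image of its projective Galois representation. If $|j(E)|_p>1$, then $y$ lies in a $p$-adic disc around a cusp. For a cusp form $\Phi$ of weight $4$ with expansion $\sum_{r>0}b(r)q^r$ at that cusp, put
\[
I(\Phi;y)\coloneqq\sum_{r>0}\frac{b(r)}{r}\,q_E^{\,r},
\]
where $q_E$ is the Tate parameter. Section \ref{sec:prelim} gives the precise definitions. Let $\Wc_g$ be the span of the products $g_1g_2$ with $g_1\in\pi_g$ and $g_2\in\pi_{\overline g}$.

\begin{thm}\label{thm:eichler}
Let $p$ be any prime, and let $E$ be a $\Q$-curve with $|j(E)|_p>1$. If $\Phi\in\Wc_g$ is defined over $\Qb$ and fixed by $H$, then $I(\Phi;y)=0$.
\end{thm}

Over $\Q$ this has an elementary consequence, which contains the example above.

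\begin{cor}\label{cor:sums}
Let $E/\Q$ be semistable of conductor $M$, with newform $\sum a(n)q^n$. Suppose that $E$ has a rational cyclic isogeny of square-free degree $N$ coprime to $M$. Then, for every $n\ge1$,
\[
\sum_{d\mid M}\frac1d\sum_{\substack{i,j\ge1\\ i+Nj=dn}}a(i)a(j)=0 .
\]
\end{cor}

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:local} we evaluate a limit of Hilbert symbols. Section \ref{sec:global} deduces Theorem \ref{thm:eichler}, and Section \ref{sec:main} deduces the other results. Examples and questions follow in Sections \ref{sec:examples} and \ref{sec:questions}.

\section*{Notation}

\begin{itemize}
\item $\A$ is the ring of finite adeles, and $h=h_ph^p$ splits an adelic matrix into its components at and away from $p$.
\item $G_K$ is the absolute Galois group of $K$. We fix embeddings of $\Qb$ into $\C$ and into each $\Qb_\ell$.
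\item $\be(r)=e^{2\pi ir}$ for $r\in\Q$, and $\mathfrak m$ is the maximal ideal of the integers of $\Qb_\ell$.
\item $\tr\colon\Qb_p\to\Q_p$ is the normalized trace. On a finite extension $K$ it equals $[K:\Q_p]^{-1}\Tr_{K/\Q_p}$.
\item Let $\vartheta=q\frac{d}{dq}$ and $\vartheta^{-1}q^r=q^r/r$. For series $u,u'$ in a root of $q$ with constant term $1$, we put
\[
\langle u,u'\rangle_q\coloneqq\vartheta^{-1}\big(\vartheta\log u\cdot\vartheta\log u'\big).
\]
The same symbol denotes the value at given roots of a number $q\in\mathfrak m$. Note that $\langle u,u'\rangle_q=c\,\langle u,u'\rangle_s$ if $s=q^c$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Modular curves and cusp forms}

Let $X_U/\Q$ be the compactified modular curve of level $U\subset\GL_2(\A)$. The non-cuspidal geometric points of the tower $(X_U)_U$ are the pairs $(\Ec,\alpha)$ up to isogeny. Here $\Ec$ is an elliptic curve, and $\alpha\colon\A^2\to V\Ec$ is a basis of its adelic Tate module. The action $(\Ec,\alpha)h=(\Ec,\alpha h)$ of $\GL_2(\A)$ is defined over $\Q$, and rational scalars act trivially. On maps and differentials, $h$ acts by pullback.

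We view cusp forms of weight $2$ as differentials, and those of weight $4$ as quadratic differentials. Let $\Sc_4$ be the $\Q$-vector space of cusp forms of weight $4$ on the tower. Then $\Sc_4\otimes\C$ is the direct sum of the pairwise non-isomorphic irreducible representations $\pi_f$.

For a Dirichlet character $\chi$, the Weil pairing gives a nowhere vanishing, locally constant function $\xi_\chi$ on the geometric tower, on which $\GL_2(\A)$ acts by $\chi\circ\det$. Multiplication by $\xi_\chi$ realizes the twist by $\chi$. In particular, twisting $g$ does not change $\Wc_g$. If $\chi^2=1$, then $\xi_\chi(y^\sigma)=\chi(\sigma)\xi_\chi(y)$.

\subsection{$\Q$-curves}

Let $E$ be a $\Q$-curve without CM. Recall that a curve with non-integral $j$-invariant has no CM. By Ribet \cite{ribet} and Khare--Wintenberger \cite{kw}, there is a newform $g$ of weight $2$ whose abelian variety $A/\Q$ is isogenous over $\Qb$ to a power of $E$. Every twist of $g$ has the same property. The algebra $\operatorname{End}_\Q(A)\otimes\Q$ is the coefficient field $\Q(g)$, of degree $\dim A$. For each embedding $\iota\colon\Q(g)\to\C$, let $\omega_\iota$ span the corresponding eigenline in $H^0(A_\C,\Omega^1)$.

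Let $\Pc_\Z$ be the direct limit over $U$ of the groups of $\Q$-morphisms $X_U\to A$ that send all cusps to $0$. It is torsion-free. Put $\Pc=\Pc_\Z\otimes\Q$. In view of the Manin--Drinfeld theorem, we have the following.

\begin{prop}[{\cite[Section 3.2]{yzz}, \cite{carayol}}]\label{prop:param}
The maps $\varphi\mapsto\varphi^*\omega_\iota$ identify the spaces $\Pc\otimes_{\Q(g),\iota}\C$ with the representations generated by the Galois conjugates of $g$. If $|j(E)|_p>1$, then the local component of $\pi_g$ at $p$ is a twist of the Steinberg representation by a character of finite order.
\end{prop}

Choose isogenies $\lambda_\sigma\colon E^\sigma\to E$ for $\sigma\in G_\Q$. They are unique up to $\Q^\times$. Given $y=(E,\alpha)$, the formula
\[
\lambda_\sigma\alpha^\sigma=\alpha\rho(\sigma)
\]
defines a continuous homomorphism $\rho\colon G_\Q\to\PGL_2(\A)$. Its image is the group $H$ of Theorem \ref{thm:eichler}.

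The rule $\Omega\mapsto\deg(\lambda_\sigma)(\lambda_\sigma^*)^{-1}\Omega^\sigma$ does not depend on the choice of $\lambda_\sigma$. It is therefore a continuous semilinear action of $G_\Q$ on the line $H^0(E,\Omega^1)^{\otimes2}$. By Hilbert's Theorem 90, there is a non-zero $\Omega=\omega^2$ with
\begin{equation}\label{eq:Omega}
\lambda_\sigma^*\Omega=\deg(\lambda_\sigma)\,\Omega^\sigma\qquad\text{for all }\sigma\in G_\Q .
\end{equation}

\subsection{Work of Harris, Kudla and Prasad}

\begin{prop}[\cite{hk,loke,prasad,prasad2}]\label{prop:HK}
Let $f$ be a newform of weight $4$ and trivial character.
\begin{enumerate}
\item[(i)] We have $\varepsilon_v(f,E)=-1$ exactly when the components of $f$, $g$, $\overline g$ at $v$ are square-integrable and the tensor product of their Jacquet--Langlands transfers has a non-zero invariant linear form. In particular, $\varepsilon_\infty(f,E)=+1$.
\item[(ii)] If all local signs are $+1$, then $L(f\otimes E\otimes E,3)\ne0$ if and only if $\pi_f\subset\Wc_g$.
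\end{enumerate}
\end{prop}

Part (ii) is usually stated as the non-vanishing of the trilinear period on $\GL_2$. Since $4=2+2$, the archimedean trilinear form is non-zero on the vectors of weights $(-4,2,2)$. So the period is non-zero exactly when $\Wc_g$ is not orthogonal to $\pi_f$. By multiplicity one, this means $\pi_f\subset\Wc_g$.

\subsection{Tate curves and Eichler integrals}

Let $\ell$ be a prime. Let $\bq\colon r\mapsto q^r$ be a homomorphism $\Q\to\Qb_\ell^\times$ with $|q|<1$. We write $\bt(\bq)$ for the Tate curve $\Gm/q^\Z$ with the basis $e_1=(\be(1/n))_n$, $e_2=(q^{1/n})_n$. For rational numbers $d>0$ and $a$, we have
\begin{equation}\label{eq:gamma}
\bt(\bq)\begin{pmatrix}d&a\\0&1\end{pmatrix}=\bt(\bq'),\qquad (q')^r=\be(ar/d)\,q^{r/d}.
\end{equation}

Every pair $y=(\Ec,\alpha)$ with $\Ec=\Gm/q^\Z$ has the form $\bt(\bq)h$. Fix $h$ and a small level $U$. As $\bq$ varies, the points $\bt(\bq)h$ fill out a punctured open unit disc around a cusp of $X_U$, whose coordinate is a root $q^{1/w}$. On this disc a cusp form $\Phi$ of weight $4$ equals $\sum_{r>0}b(r)q^r(dq/q)^2$, with bounded coefficients.

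We define $I(\Phi;y)$ as the value at $y$ of the primitive of $\Phi/(dq/q)$ that vanishes at the cusp. This depends only on $\Phi$ and the pair $(\Ec,\alpha)$. Hence it commutes with the action of $G_{\Q_\ell}$, and $I(\Phi;yh')=I(h'\Phi;y)$. For a non-zero $\Omega\in H^0(\Ec,\Omega^1)^{\otimes2}$ we put
\[
I(\Phi;y,\Omega)\coloneqq\frac{(dz/z)^2}{\Omega}\,I(\Phi;y),
\]
where $z$ is the coordinate on $\Gm$.

\begin{lemma}\label{lem:tate}\
\begin{enumerate}
\item[(i)] Let $\lambda\colon\Ec\to\Ec'$ be an isogeny with $\lambda^*\Omega'=\deg(\lambda)\Omega$. Then
\[
I(\Phi;(\Ec',\lambda\alpha),\Omega')=I(\Phi;(\Ec,\alpha),\Omega).
\]
\item[(ii)] Let $\psi$ be a morphism from $X_U$ to a Tate curve over $\Qb_\ell$ that sends the cusps to $0$. Then $\bq\mapsto\psi(\bt(\bq)h)$ lifts uniquely to a $\Gm$-valued series $u\in1+q^{1/w}\Oc_K[[q^{1/w}]]$, for some finite extension $K/\Q_\ell$.
\item[(iii)] Let $\psi,\psi'\colon X_U\to\Ec$ be as in (ii), with lifts $u,u'$ on the disc of $y=(\Ec,\alpha)$. Then $I(\psi^*\omega\cdot\psi'^*\omega;y,\omega^2)=\langle u,u'\rangle_q$ for every non-zero $\omega\in H^0(\Ec,\Omega^1)$.
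\end{enumerate}
\end{lemma}

\begin{proof}
(i) Up to sign, $\lambda$ is induced by $z\mapsto z^m$, where $q^m=(q')^d$ and $\deg\lambda=md$. By \eqref{eq:gamma}, we have $dq'/q'=(m/d)\,dq/q$ on the disc. So $I(\Phi;y)$ is multiplied by $d/m$. The factor $(dz/z)^2/\Omega$ is multiplied by $m^2/(md)$.

(ii) The Berkovich open disc is simply connected, and the Tate uniformization is a topological covering \cite{berk}. So there is a unique analytic lift with $u(0)=1$. It has no zeros in the open unit disc, so its Newton polygon shows that its coefficients are integral.

(iii) The left side does not depend on $\omega$. Take $\omega=dz/z$, so that $\psi^*\omega=d\log u$.
\end{proof}

\subsection{Symbols of measures}\label{sec:symbols}

Let $K$ be a field of characteristic $0$, and let $\mathcal G$ be $\Gm$ or an elliptic curve over $K$. Let $B,B'$ be profinite $G_K$-sets. Let $\nu,\nu'$ be $G_K$-equivariant, finitely additive functions on their compact open subsets, with values in $\mathcal G(\overline K)$. We call these \emph{measures}. A \emph{kernel} is a continuous $G_K$-equivariant map
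\[
k\colon B\times B'\to\Hom\big(T_p\mathcal G\otimes T_p\mathcal G,\Z_p(1)\big).
\]

Given $n$, choose finite $G_K$-stable partitions $\Sigma,\Sigma'$ of $B,B'$ such that $k$ is constant modulo $p^n$ on each cell $S\times S'$. The family $(\nu(S))_{S\in\Sigma}$ is a $G_K$-invariant element of $\mathcal G(\overline K)^\Sigma$. It therefore has a Kummer class in $H^1(K,\mathcal G[p^n]^\Sigma)$, and likewise for $\nu'$. Let
\[
c_n(\nu,\nu';k)\in H^2(K,\mu_{p^n})
\]
be the cup product of these classes under the pairing $\sum_{S,S'}k(S,S')(P_S\otimes P'_{S'})$.

For finer partitions the pairing factors through summation over cells, so $c_n$ does not depend on the partitions. By Shapiro's lemma, $c_n$ is a sum over the orbits of pairs $(S,S')$. Each term is the corestriction of the cup product of the Kummer classes of $\nu(S)$ and $\nu'(S')$. The construction is linear in $k$. It is compatible with changing $n$, with extending $K$, and with the uniformization of a Tate curve by $\Gm$.

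If $K$ is a finite extension of $\Q_p$, the invariants of the $c_n$ define
\[
[\nu,\nu';k]_K\in\varprojlim\Z/p^n=\Z_p .
\]
We extend this by linearity to kernels with values in $\Q_p(1)$. The result is continuous for uniform convergence of kernels. Passing to a finite extension of $K$ multiplies it by the degree.

\section{An explicit reciprocity law}\label{sec:local}

Let $K/\Q_p$ be finite and let $s\in K$ with $0<|s|<1$. Fix compatible roots $s^{1/p^m}$ and put $\zeta_m=\be(1/p^m)$. We let $G_K$ act on $\Z_p$ by identifying $a$ with $(\zeta_m^as^{1/p^m})_m$. The basis $(\zeta_m)_m$ of $\Z_p(1)$ turns kernels for $\Gm$ into scalar functions, and $1/(b-a)$ is an equivariant one.

Fix $e\ge1$. Following Coleman \cite{coleman}, we consider series $u\in1+X\Oc_K[[X]]$ with
\begin{equation}\label{eq:coherent}
\prod_{\zeta^{p^e}=1}u(\zeta X)=u\big(X^{p^e}\big),
\end{equation}
and call them \emph{coherent}. For such $u$, the rule
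\[
u_{a+p^m\Z_p}\coloneqq u\big(\zeta_m^as^{1/p^m}\big),\qquad e\mid m,
\]
extends multiplicatively to a series $u_B$ for every compact open $B\subset\Z_p$. The values of these series form a measure on $\Z_p$.

\begin{prop}\label{prop:explicit}
Let $u,u'$ be coherent. Let $B,B'\subset\Z_p$ be disjoint, compact open and $G_K$-stable, and let $\nu,\nu'$ be the resulting measures on $B,B'$. Then
\[
\Big[\nu,\nu';\frac1{b-a}\Big]_K=\epsilon\,[K:\Q_p]\,\tr\langle u_B,u'_{B'}\rangle_s .
\]
The sign $\epsilon$ depends only on the conventions for cup products and invariants.
\end{prop}

\begin{lemma}\label{lem:product}
A coherent series is an $X$-adically convergent product of factors $(1-\xi X^i)^c$, where $c\in\Z_p$ and $\xi\in K$ is a root of unity of order prime to $p$.
\end{lemma}

\begin{proof}
Let $w$ be coherent over a field with uniformizer $\varpi$, and suppose that $w\equiv1\pmod{\varpi^j}$ with $j\ge1$. Since $\sum_\zeta(w(\zeta X)-1)$ is divisible by $p\varpi^j$, equation \eqref{eq:coherent} gives $w\equiv1\pmod{\varpi^{j+1}}$. Hence $w=1$.

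Apply this to $w=u^\sigma/u$, with $\sigma$ in the inertia group of $\Q_p$. It follows that the coefficients of $u$ lie in the maximal unramified subring of $\Oc_K$. That ring is spanned over $\Z_p$ by the $\xi$. So the factors can be removed one degree at a time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:explicit}]
\emph{Step 1: Reduction to Hilbert symbols.}
Both sides are additive in $B$ and $B'$, and both scale by the degree when $K$ is enlarged. So we may assume that
\[
B=a_0+p^c\Z_p,\qquad B'=b_0+p^c\Z_p,\qquad \zeta_c,\ s^{1/p^c}\in K .
\]
Put $c_0=v_p(b_0-a_0)<c$. Let $m$ be a large multiple of $e$, and put $n=m-c_0$ and $R=p^{m-c}$.

To a pair $(a,b)\in B\times B'$ modulo $p^m$ we attach $T=\zeta_m^as^{1/p^m}$ and $Z=\zeta_m^{b-a}$. This identifies such pairs with the geometric points of the \'etale $K$-algebra
\[
\Lambda=K[T,Z]/(T^R-T_0,\,Z^R-Z_0),\qquad T_0=\zeta_c^{a_0}s^{1/p^c},\quad Z_0=\zeta_c^{b_0-a_0}.
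\]
In every factor of $\Lambda$, the root of unity $Z$ has order exactly $p^n$. Modulo $p^n$, the kernel $p^{c_0}/(b-a)$ is the map $Z\otimes\zeta\mapsto\zeta$.

For $x,x'\in\Lambda^\times$, let $(x,x')\in\Z/p^n$ be the sum of the Hilbert symbols of the factors of $\Lambda$, written additively to the base $Z$. Then
\begin{equation}\label{eq:riemann}
p^{c_0}\Big[\nu,\nu';\frac1{b-a}\Big]_K\equiv\big(u(T),u'(ZT)\big)\pmod{p^n}.
\end{equation}
For a principal unit $x$, the Artin--Hasse formula \cite{ah} gives
\begin{equation}\label{eq:AH}
(x,Z)\equiv\epsilon\,p^{-n}\Tr_{\Lambda/\Q_p}\log x\pmod{p^{n-1}}.
\end{equation}
Indeed, in each factor the Artin symbol of $x$ acts on $\mu_{p^\infty}$ through the inverse of the norm of $x$ to $\Q_p$. The same formula holds for every subalgebra of $\Lambda$ that contains $Z$.

\emph{Step 2: A differential model for the symbol.}
Now regard $T,Z$ as variables. Put $\mathcal R=\Oc_K[Z][[T]]$, $D_T=T\partial_T$, $D_Z=Z\partial_Z$ and
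\[
J(x,x')=D_T\log x\cdot D_Z\log x'-D_Z\log x\cdot D_T\log x' .
\]
On $T\mathcal R$ define $\Theta=p^{-n}\Tr_{\Lambda/\Q_p}\circ D_T^{-1}$. For $\delta\in\Oc_K$, it kills $\delta Z^jT^i$ unless $R$ divides both $i$ and $j$. Moreover,
\begin{equation}\label{eq:Theta}
\Theta\big(\delta Z^{Rj}T^{Ri}\big)=\frac{p^{c_0-c}}{i}\Tr_{K/\Q_p}\big(\delta Z_0^jT_0^i\big).
\end{equation}

A \emph{monomial} is an element $\xi Z^jT^i$ with $i\ge1$, $j\ge0$ and $\xi$ as in Lemma \ref{lem:product}. Let $x\in1+T\mathcal R$, and let $x'$ be a product of $\pm\xi$, $Z$, $T$ and elements of $1+T\mathcal R$. We put
\[
\Delta(x,x')=(x,x')-\epsilon\,\Theta(J(x,x'))\ \in\ \Q_p/p^{\lfloor n/2\rfloor}\Z_p .
\]
This is bimultiplicative. On $1+T\mathcal R$ it is antisymmetric and $\Z_p$-bilinear. We will show that $\Delta(u(T),u'(ZT))=0$ for large $n$.

First, for large $n$ we have
\begin{equation}\label{eq:deep}
\Delta(x,x')=0\qquad\text{if }x\in1+T^i\mathcal R\text{ with }i>Rn^2 .
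\end{equation}
Indeed, $|x-1|<|T_0|^{n^2}$ in $\Lambda$, so $x$ is a $p^n$-th power. Also $\Theta(J(x,x'))\in p^n\Z_p$ by \eqref{eq:Theta}.

\emph{Step 3: Symbols with a monomial.}
Let $x=1-\xi Z^jT^i$. For a root of unity $\xi'$ of order prime to $p$, we have $2(x,\pm\xi')=0$ and $J(x,\pm\xi')=0$. So $\Delta(x,\pm\xi')=0$. Since $J(x,Z)=D_T\log x$, formula \eqref{eq:AH} gives $\Delta(x,Z)=0$.

Next we show that $\Delta(x,T)=0$. By \eqref{eq:deep} we may assume that $i\le Rn^2$. Write $i=Pi'$ with $P=\gcd(i,R)$. Then $x$ lies in the subalgebra $\Lambda_1=K[Z,T^P]$. The algebra $\Lambda$ is free of rank $P$ over $\Lambda_1$, and the norm of $T$ is $\pm T^P$. The projection formula and the Steinberg relation give
\[
(x,T)=(x,\pm T^P)_{\Lambda_1},\qquad i'\,(x,T^P)_{\Lambda_1}+j\,(x,Z)_{\Lambda_1}=0 .
\]
On the other hand, $J(x,T)=-(j/i)D_T\log x$. Using \eqref{eq:AH} for $\Lambda_1$, we obtain
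\[
i'\,(x,T)\equiv-\epsilon\,\frac{j}{Pp^n}\Tr_{\Lambda/\Q_p}\log x=i'\,\epsilon\,\Theta(J(x,T))\pmod{p^{n-1}}.
\]
Either $p\nmid i'$, or $P=R$ and $i'\le n^2$. In both cases $v_p(i')\le2\log n/\log p$, and the claim follows for large $n$. Altogether, $\Delta(1-W,\pm W')=0$ for all monomials $W,W'$.

\emph{Step 4: Conclusion.}
The Steinberg relation for
\[
\frac{1-W}{1-WW'}+\frac{W(1-W')}{1-WW'}=1
\]
holds for both the Hilbert symbol and $J$. It yields
\[
\Delta(1-W,1-W')=\Delta(1-W,1-WW')+\Delta(1-WW',1-W')+\Delta(1-WW',-W).
\]
The last term vanishes by Step 3. Descending induction on the sum of the $T$-degrees, starting from \eqref{eq:deep}, shows that $\Delta(1-W,1-W')=0$ for all monomials. Lemma \ref{lem:product} and \eqref{eq:deep} now give $\Delta(u(T),u'(ZT))=0$.

Finally, $J(u(T),u'(ZT))=D_T\log u(T)\cdot D_T\log u'(ZT)$ and $s\frac{d}{ds}=p^{-m}D_T$. Summing over the pairs $(a,b)$ gives
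\[
\langle u_B,u'_{B'}\rangle_s=p^{-m}\Tr_{\Lambda/K}D_T^{-1}J\big(u(T),u'(ZT)\big).
\]
Hence $\Theta(J(u(T),u'(ZT)))=p^{c_0}\Tr_{K/\Q_p}\langle u_B,u'_{B'}\rangle_s$. Compare this with \eqref{eq:riemann} and let $m\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:eichler}}\label{sec:global}

Let $y=(E,\alpha)$ be as in the theorem, and let $\Omega=\omega^2$ satisfy \eqref{eq:Omega}. The conjugates of $E$ are isogenous to $E$, so $j(E)$ is non-integral at every place above $p$.

Every character of $\Q_p^\times$ of finite order is the local component of a Dirichlet character. By Proposition \ref{prop:param}, we may therefore twist $g$ so that its component at $p$ is the Steinberg representation. Then, as a representation of $\GL_2(\Q_p)$, the space $\Pc$ is a sum of copies of $C^\infty(\PP^1(\Q_p),\Q)/\Q$.

\subsection{Self-points and Hilbert reciprocity}

\begin{prop}\label{prop:reciprocity}
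Let $\varphi,\varphi'\in\Pc$ and $\beta,\beta'\in\Hom_{\Qb}(A,E)\otimes\Q$. Put $\Phi=(\beta\varphi)^*\omega\cdot(\beta'\varphi')^*\omega$. Then
\[
\int_{G_\Q}I(\Phi^\sigma;y^\sigma,\Omega^\sigma)\,d\sigma=0 .
\]
The integrand is locally constant, so this is a finite average.
\end{prop}

\begin{proof}
\emph{Step 1: The Brauer class.}
Consider finitely additive maps $\mu$ from the compact open subsets of $\PP^1(\Q_p)$ to $\Pc_\Z$ such that
\[
\mu(\PP^1(\Q_p))=0,\qquad \mu(\gamma S)=\gamma\mu(S)\quad\text{for }\gamma\in\GL_2(\Q_p).
\]
Every compact open set is a finite disjoint union of translates of $\Z_p$. So each copy of the Steinberg representation in $\Pc$ gives such a map, after clearing the denominator of $\mu(\Z_p)$. For the same reason, all values of $\mu$ are fixed by a single compact open subgroup $U^p$ away from $p$.

The assertion is $\Q$-linear in each of $\varphi,\varphi',\beta,\beta'$. Since $\mu(S)=-\mu(\PP^1(\Q_p)\setminus S)$, we may assume that $\varphi=\mu(B)$ and $\varphi'=\mu'(B')$ with $B$ and $B'$ \emph{disjoint}. We may also assume that $\beta,\beta'$ are homomorphisms. Choose a small level $U=U_pU^p$ such that $U^p$ fixes $\mu,\mu'$ and $U_p$ stabilizes $B,B'$.

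Choose a totally imaginary number field $F$ with the following properties. The objects $E,\omega,\beta,\beta'$ are defined over $F$. The curve $E/F$ has good or split multiplicative reduction everywhere. The group $G_F$ fixes the coset $\alpha U$.

We identify $\PP^1(\Q_p)$ with the set of lines in $V_pE$ by means of $\alpha$. Then
\[
\nu(S)=\beta\big(\mu(S)(y)\big),\qquad \nu'(S)=\beta'\big(\mu'(S)(y)\big)
\]
are $G_F$-equivariant measures with values in $E(\Qb)$. For distinct lines $l,l'$, let $\mathrm{pr}_{l,l'}$ be the projection onto $l$ along $l'$. Using the Weil pairing, define a kernel on $B\times B'$ by
\[
k(l,l')(P\otimes P')=\langle\mathrm{pr}_{l,l'}P,P'\rangle_{\mathrm{Weil}} .
\]
This is where we use that the measures take values in the same curve whose Tate module indexes them. After multiplying $k$ by a power of $p$, we obtain classes $c_n\in H^2(F,\mu_{p^n})$. The local invariants of each $c_n$ add up to zero.

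\emph{Step 2: The places $v\nmid p$.}
If $E$ has good reduction at $v$, then both Kummer classes are unramified, and their cup product vanishes. Otherwise $E$ is a Tate curve over $F_v$. By Lemma \ref{lem:tate}(ii), $\nu$ then takes values in the subgroup $1+\mathfrak m$ of $E(\overline F_v)$. This subgroup is uniquely $p$-divisible, so the Kummer class of $\nu$ vanishes. Hence
\begin{equation}\label{eq:sumzero}
\sum_{v\mid p}[\nu,\nu';k]_{F_v}=0 .
\end{equation}

\emph{Step 3: The measures at a place $v\mid p$.}
After conjugating all the data, we may assume that $v$ is given by our fixed embedding. Write $y=\bt(\bq)h$. We now label the line spanned by $ae_1+e_2$ by $a\in\Q_p$, and the line spanned by $e_1$ by $\infty$. In these coordinates $B,B'$ become $h_pB,h_pB'$, which we again call $B,B'$, and $\nu(S)=\beta(\mu(S)(\bt(\bq)h^p))$.

Let $u_S$ and $u'_S$ be the lifts from Lemma \ref{lem:tate}(ii). They are multiplicative in $S$. Their values lie in $1+\mathfrak m$, which injects into $E(\Qb_p)$. So they lift $\nu,\nu'$ to measures with values in $\Gm$. By Lemma \ref{lem:tate}(iii),
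\[
I(\Phi;y,\Omega)=\langle u_B,u'_{B'}\rangle_q .
\]
We have $\mathrm{pr}_{a,b}\,e_1=(ae_1+e_2)/(a-b)$. So the restriction of $k$ to $T_p\Gm\otimes T_p\Gm$ is $\pm1/(b-a)$, with a sign that depends only on the convention for the Weil pairing. It is $0$ if $a$ or $b$ is $\infty$.

Choose $M$ prime to $p$ such that $h^pU^p(h^p)^{-1}$ contains the principal congruence subgroup of level $M$ away from $p$. Let $e$ be the order of $p$ modulo $M$. For $m\in e\Z$ and $a\in M\Z[\frac1p]$, the matrix $\gamma=\left(\begin{smallmatrix}p^m&a\\0&1\end{smallmatrix}\right)$ satisfies $\gamma^ph^p\in h^pU^p$. Thus
\[
\mu(\Z_p)\big(\bt(\bq)\gamma h^p\big)=\mu(a+p^m\Z_p)\big(\bt(\bq)h^p\big).
\]
Combine this with \eqref{eq:gamma}. The case $m=0$, $a=M$ shows that $u_{\Z_p}=u(q^{1/M})$ for a power series $u$. The general case gives
\begin{equation}\label{eq:balls}
u_{a+p^m\Z_p}=u\Big(\be\Big(\frac{a}{Mp^m}\Big)\,q^{1/(Mp^m)}\Big).
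\end{equation}
By additivity, $u$ is coherent. The same statements hold for $u'$.

\emph{Step 4: The invariant at $v$.}
Let $K$ be a finite extension of $F_v$ containing $q^{1/M}$ and the coefficients of $u,u'$. For a large multiple $\kappa$ of $e$, let $B_\kappa,B'_\kappa$ be the intersections of $B,B'$ with $p^{-\kappa}\Z_p$. They are $G_K$-stable. Let $k_\kappa$ be $1/(b-a)$ on $B_\kappa\times B'_\kappa$, and $0$ elsewhere.

Put $s=q^{p^\kappa/M}$, and use the coordinate $p^\kappa a/M$ on $p^{-\kappa}\Z_p$. Then \eqref{eq:balls} is the measure of Section \ref{sec:local}. This change of variables scales both $1/(b-a)$ and the bracket by $p^\kappa/M$. So Proposition \ref{prop:explicit} gives
\[
[\nu,\nu';k_\kappa]_K=\epsilon\,[K:\Q_p]\,\tr\langle u_{B_\kappa},u'_{B'_\kappa}\rangle_q .
\]

Let $\kappa\to\infty$. The kernels $k_\kappa$ converge uniformly to $1/(b-a)$. If $\infty\notin B\cup B'$, then $B_\kappa=B$ and $B'_\kappa=B'$ for large $\kappa$. If, say, $\infty\in B$, then $B'_\kappa=B'$ and
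\[
u_{B_\kappa}=u_B\cdot u\big(q^{p^\kappa/M}\big),
\]
because the total mass is zero. The coefficients of $\vartheta\log u(q^{p^\kappa/M})$ are divisible by $p^\kappa$. So the brackets converge to $\langle u_B,u'_{B'}\rangle_q$ inside a fixed finite extension of $\Q_p$, on which $\tr$ is continuous. We conclude that
\[
[\nu,\nu';k]_{F_v}=\pm[F_v:\Q_p]\,\tr I(\Phi;y,\Omega),
\]
with a sign independent of $v$.

Since $I$ commutes with $G_{\Q_p}$, the right side is, up to this sign, the sum of $I(\Phi^\tau;y^\tau,\Omega^\tau)$ over the embeddings $\tau\colon F\to\Qb_p$ that induce $v$. The proposition now follows from \eqref{eq:sumzero}.
\end{proof}

\subsection{Descent to $\Q$}

\begin{proof}[Proof of Theorem \ref{thm:eichler}]
Put $\mathcal H=\Hom_{\Qb}(A,E)\otimes\Q$. Since $A$ is isogenous to a power of $E$, the map $\beta\mapsto\beta^*\omega$ is an isomorphism $\mathcal H\otimes\C\to H^0(A_\C,\Omega^1)$.

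A polarization $\eta$ of $A$ over $\Q$ gives a positive definite form $(\beta,\beta')\mapsto\beta\eta^{-1}\beta'^{\vee}\in\Q$ on $\mathcal H$. Let $(\beta_i)$ and $(\beta'_i)$ be dual bases, and put
\[
\Xi=\sum_i\beta_i^*\omega\otimes\beta_i'^*\omega\ \in\ H^0(A_{\Qb},\Omega^1)^{\otimes2}.
\]
The map $\beta\mapsto\lambda_\sigma\beta^\sigma$ multiplies the form by $\deg\lambda_\sigma$. Hence
\[
\sum_i\lambda_\sigma\beta_i^\sigma\otimes\lambda_\sigma\beta_i'^{\sigma}=\deg(\lambda_\sigma)\sum_i\beta_i\otimes\beta_i' .
\]
Together with \eqref{eq:Omega}, this shows that $\Xi$ is defined over $\Q$. The tensor $\Xi$ is non-degenerate, and the Rosati involution of $\Q(g)$ is complex conjugation. So $\Xi=\sum_\iota c_\iota\,\omega_\iota\otimes\omega_{\overline\iota}$ with all $c_\iota\ne0$.

Let $\Wc\subset\Sc_4$ be the $\Q$-span of the forms
\[
\sum_i(\beta_i\varphi)^*\omega\cdot(\beta'_i\varphi')^*\omega=\sum_\iota c_\iota\,\varphi^*\omega_\iota\cdot\varphi'^*\omega_{\overline\iota},\qquad\varphi,\varphi'\in\Pc .
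\]
It is stable under $\GL_2(\A)$, and the center acts trivially on it. By Proposition \ref{prop:param}, $\Wc\otimes\C$ contains $\Wc_g$.

Let $\Phi\in\Wc^H$. Then $\Phi^\sigma=\Phi$. By Lemma \ref{lem:tate}(i) and \eqref{eq:Omega},
\[
I(\Phi;y^\sigma,\Omega^\sigma)=I(\Phi;y\rho(\sigma),\Omega)=I(\rho(\sigma)\Phi;y,\Omega)=I(\Phi;y,\Omega).
\]
Proposition \ref{prop:reciprocity} therefore gives $I(\Phi;y)=0$. By linearity, the same holds on $\Wc^H\otimes\Qb=(\Wc\otimes\Qb)^H$, which contains all forms in the theorem.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:general} and of the corollaries}\label{sec:main}

\subsection{Square-free level}

The following argument is a weight $4$ analogue of Mazur's formal immersion method \cite{mazur}.

\begin{prop}\label{prop:notin}
Let $N$ be square-free and let $f\in S_4(N)$ be a newform. Let $(E,C)$ represent a rational point of $X_0^*(N)$ with $|j(E)|_p>1$ for an odd prime $p$. Then $\pi_{f\otimes\chi_D}\not\subset\Wc_g$.
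\end{prop}

\begin{proof}
Let $\ell\mid N$. Over $\Qb_p$, the involution $W_\ell$ interchanges the cases $C[\ell]=\mu_\ell$ and $C[\ell]\ne\mu_\ell$, and it does not affect this condition at the other primes. So exactly one Atkin--Lehner translate of $(E,C)$ has the form $(\Gm/q^\Z,\mu_N)$. We replace $(E,C)$ by it, which changes neither $g$ nor $\chi_D$. By uniqueness, this point is fixed by $G_{\Q_p}$. Hence $q\in p\Z_p$.

Let $y=(E,\alpha)$ lie above $(E,C)$. Then $\rho(\sigma)$ induces $W_{d(\sigma)}$ on $X_0(N)$, so $\rho(\sigma)f=\chi_D(\sigma)f$. Put $\xi=\xi_{\chi_D}$. From $\xi(y\rho(\sigma))=\xi(y^\sigma)=\chi_D(\sigma)\xi(y)$ we get $\rho(\sigma)\xi=\chi_D(\sigma)\xi$. Thus $\xi f\in\pi_{f\otimes\chi_D}$ is fixed by $H$, and
\[
I(\xi f;y)=\xi(y)\sum_{n\ge1}\frac{a_f(n)}{n}\,q^n .
\]
The $a_f(n)$ are algebraic integers with $a_f(1)=1$. Since $p$ is odd, $n-1>v_p(n)$ for $n\ge2$. So the first term is strictly larger than all others, and the sum is non-zero. By Theorem \ref{thm:eichler}, $\xi f\notin\Wc_g$.
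\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At primes not dividing $N$, the component of $f\otimes\chi_D$ is a principal series. By Proposition \ref{prop:HK}(i), the local signs at these primes and at infinity are $+1$. If exactly one local sign is $-1$, the central value vanishes by the functional equation. If there is none, apply Propositions \ref{prop:HK}(ii) and \ref{prop:notin}. In both cases \eqref{eq:factor} gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinite}]
The curve $X_0^*(N)$ has a unique cusp, and its genus is at most $1$ by Faltings' theorem. Let $p$ be an odd prime. There is a non-cuspidal rational point that is close to the cusp at all primes dividing $pN$. In genus $0$ this is weak approximation. In genus $1$, take the cusp as origin and use a highly divisible multiple of a point of infinite order.

For the corresponding curve $E$, the invariant $j(E)$ is non-integral at all these primes. So we obtain infinitely many isogeny classes as $p$ varies.

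Let $\ell\mid N$. Since $f|W_\ell=f$, the Jacquet--Langlands transfer of $f$ at $\ell$ is the non-trivial unramified quadratic character. The transfers of $g$ and $\overline g$ are mutually inverse characters. So all local signs are $+1$ by Proposition \ref{prop:HK}(i). Since $L(f,2)\ne0$, the sign of $f$ is $+1$, and hence so is the sign of $f\otimes\Sym^2E$. Its central value vanishes by Theorem \ref{thm:main}, and the order of vanishing is even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sums}]
Since $S_2(2)=0$, an odd prime $p$ divides $M$, and $|j(E)|_p>1$. The form $G(z)=g(z)g(Nz)$ lies in $\Wc_g$, and so does its trace from level $MN$ to level $N$. If the trace were non-zero, $\Wc_g$ would contain $\pi_f$ for a newform $f$ of some level $N'\mid N$. This contradicts Proposition \ref{prop:notin}, applied to the rational point of $X_0(N')$ given by $E$.

For $\ell\mid M$, the trace that removes $\ell$ from the level is $G\mapsto G+\ell^{-1}G|W_\ell|U_\ell$. Both factors of $G$ have the same $W_\ell$-eigenvalue, so $G|W_\ell=G$. Operators at different primes commute. Hence $\sum_{d\mid M}d^{-1}G|U_d=0$, and the corollary follows by taking the $n$-th coefficient.
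\end{proof}

\subsection{Arbitrary level}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume that $X_U$ has a rational point, so that it is geometrically connected. Fix a non-zero $\phi\in\pi_f^U$ defined over $\Qb$. Let $y=(E,\alpha)$ lie above a rational point, with $\alpha$ an integral basis, and suppose that $|j(E)|_p>1$. Then $H\subset U$.

As before, we may assume that all local signs are $+1$. If $L(f\otimes E\otimes E,3)\ne0$, then Proposition \ref{prop:HK}(ii) and Theorem \ref{thm:eichler} give $I(\phi;y)=0$. We show that this happens for only finitely many rational points.

Choose $w\ge3$ such that $X_U$ is covered by the curve $X(w)$ of full level $w$, and let $d$ be the degree of the covering. At each of the finitely many cusps of $X(w)$, the form $\phi$ has an expansion $\sum_{m\ge m_0}b_mt^m$, with $t=q^{1/w}$ and $b_{m_0}\ne0$. The $b_m$ lie in a number field and have bounded denominators. Since $j(E)$ has degree at most $d$, the value of $t$ at $y$ satisfies $v_p(t)\ge1/(dw)$. Moreover,
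\[
I(\phi;y)=w\sum_{m\ge m_0}\frac{b_m}{m}\,t^m .
\]

If $p$ is large, then all $b_m$ are integral, $b_{m_0}/m_0$ is a unit, and $m-m_0>dw\,v_p(m)$ for all $m>m_0$. So the first term dominates, and $I(\phi;y)\ne0$. For each of the finitely many other primes, the series has only finitely many zeros in the closed disc $v_p(t)\ge1/(dw)$.
\end{proof}

\section{Numerical examples}\label{sec:examples}

\subsection{Weight $4$, levels $7$, $15$ and $22$}

The forms $7$.$4$.a.a, $15$.$4$.a.b and $22$.$4$.a.b of \cite{mmrw} are fixed by all Atkin--Lehner involutions, and the three curves $X_0^*(N)$ have genus $0$. To apply Corollary \ref{cor:infinite}, it remains to check that $L(f,2)\ne0$. We have
\[
L(f,2)=2\sum_{n\ge1}\frac{a_f(n)}{n^2}\,\kappa_n,\qquad \kappa_n=\Big(1+\frac{2\pi n}{\sqrt N}\Big)e^{-2\pi n/\sqrt N}.
\]
The ratios $\kappa_n/\kappa_1$ increase with $N$. At $N=22$ one finds $\kappa_2<0.42\,\kappa_1$ and $\sum_{n\ge3}\kappa_n<0.22\,\kappa_1$. In all three cases $|a_f(2)|\le3$, and Deligne's bound gives $|a_f(n)|\le2n^2$. So $L(f,2)>0$.

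\subsection{Weight $4$, levels $5$ and $7$}

Here $S_4(N)$ is spanned by a single newform $f$. Put $c(n)=\sum_{i+Nj=n}a(i)a(j)$. The table shows the case $n=1$ of Corollary \ref{cor:sums}, together with curves that have no $N$-isogeny. We use Cremona's labels, and we omit $c(1)=c(2)=0$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|l|c|}
\hline
N&E&N\text{-isogeny}&c(d)\text{ for }d\mid M&\sum_{d\mid M}c(d)/d\\
\hline
5&11\mathrm a&\text{yes}&c(11)=0&0\\
5&38\mathrm b&\text{yes}&c(19)=0,\ c(38)=0&0\\
5&14\mathrm a&\text{no}&c(7)=-1,\ c(14)=0&-1/7\\
\hline
7&26\mathrm b&\text{yes}&c(13)=-3,\ c(26)=6&0\\
7&26\mathrm a&\text{no}&c(13)=-1,\ c(26)=-2&-2/13\\
7&11\mathrm a&\text{no}&c(11)=2&2/11\\
\hline
\end{array}
\]
In the three rows without an isogeny, Proposition \ref{prop:HK} shows that $L(f\otimes\Sym^2E,3)\ne0$. As a further check, take $11$a with $N=5$ and $n=6$. Then $c(6)=1$ and $c(66)=-11$, as the corollary requires.

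\section{Questions for future work}\label{sec:questions}

\begin{enumerate}
\item Does \eqref{eq:prediction} hold in higher weight? For Ramanujan's $\Delta$ it suggests that $L(\Delta\otimes\Sym^{10}E,11)=0$ for elliptic curves $E/\Q$ with no level structure at all. Our argument stops at weight $4$, because a Brauer class is a product of only two Kummer classes.
\item If a positive even number of local signs equals $-1$, the relevant period lives on a Shimura curve. Can the sign condition in Theorem \ref{thm:main} be removed? What happens when $j(E)$ is integral?
\item In Corollary \ref{cor:infinite}, the Beilinson--Bloch conjecture predicts at least two independent cycles. The rational point supplies one. Is there a uniform construction of a second?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ah} E. Artin and H. Hasse, \emph{Die beiden Erg\"anzungss\"atze zum Reziprozit\"atsgesetz der $l^n$-ten Potenzreste im K\"orper der $l^n$-ten Einheitswurzeln}, Abh. Math. Sem. Univ. Hamburg 6 (1928).

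\bibitem{berk} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{bd} M. Bertolini and H. Darmon, \emph{Heegner points on Mumford--Tate curves}, Invent. Math. 126 (1996).

\bibitem{bdp} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).

\bibitem{bsv} M. Bertolini, M. A. Seveso and R. Venerucci, \emph{Reciprocity laws for balanced diagonal classes}, Ast\'erisque 434 (2022).

\bibitem{bf} F. Brown and T. J. Fonseca, \emph{Single-valued periods of meromorphic modular forms and a motivic interpretation of the Gross--Zagier conjecture}, arXiv:2508.04844.

\bibitem{bst} J. Buhler, C. Schoen and J. Top, \emph{Cycles, $L$-functions and triple products of elliptic curves}, J. Reine Angew. Math. 492 (1997).

\bibitem{carayol} H. Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

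\bibitem{cw} J. Coates and A. Wiles, \emph{On the conjecture of Birch and Swinnerton-Dyer}, Invent. Math. 39 (1977).

\bibitem{coleman} R. Coleman, \emph{Division values in local fields}, Invent. Math. 53 (1979).

\bibitem{ckrs} J. B. Conrey, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{On the frequency of vanishing of quadratic twists of modular $L$-functions}, in Number theory for the millennium I, 2002.

\bibitem{dr} H. Darmon and V. Rotger, \emph{Diagonal cycles and Euler systems II}, J. Amer. Math. Soc. 30 (2017).

\bibitem{dw} C. Delaunay and C. Wuthrich, \emph{Self-points on elliptic curves of prime conductor}, Int. J. Number Theory 5 (2009).

\bibitem{dom} C. Dombrowsky, \emph{Central values of $L$-functions of twisted modular forms and local polynomials}, arXiv:2602.01950.

\bibitem{egkr} S. Ehlen, P. Guerzhoy, B. Kane and L. Rolen, \emph{Central $L$-values of elliptic curves and local polynomials}, arXiv:1803.10555.

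\bibitem{gj} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{gm} F. Gouv\^ea and B. Mazur, \emph{The square-free sieve and the rank of elliptic curves}, J. Amer. Math. Soc. 4 (1991).

\bibitem{hk} M. Harris and S. Kudla, \emph{On a conjecture of Jacquet}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem{jin} S. Jin, \emph{Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists}, arXiv:2612.28377.

\bibitem{kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).

\bibitem{kw} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I), (II)}, Invent. Math. 178 (2009).

\bibitem{loke} H. Y. Loke, \emph{Trilinear forms of $\mathfrak{gl}_2$}, Pacific J. Math. 197 (2001).

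\bibitem{mmrw} J. Males, A. Mono, L. Rolen and I. Wagner, \emph{Central $L$-values of newforms and local polynomials}, arXiv:2306.15519.

\bibitem{mazur} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).

\bibitem{oai} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint, 2026.

\bibitem{peng} H. Peng, \emph{On the Beilinson--Bloch--Kato conjecture for polarized motives}, arXiv:2509.18615.

\bibitem{prasad} D. Prasad, \emph{Trilinear forms for representations of $\GL(2)$ and local $\epsilon$-factors}, Compositio Math. 75 (1990).

\bibitem{prasad2} D. Prasad, \emph{Relating invariant linear form and local epsilon factors via global methods}, Duke Math. J. 138 (2007).

\bibitem{ribet} K. Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, in Modular curves and abelian varieties, Progr. Math. 224, 2004.

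\bibitem{ss} A. Shnidman and N. Sweeting, \emph{Griffiths non-vanishing in families of triple products of curves}, arXiv:2612.00332.

\bibitem{wu} C. Wuthrich, \emph{Self-points on elliptic curves}, Algebra Number Theory 3 (2009).

\bibitem{yzz} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Stud. 184, 2013.

\end{thebibliography}

\end{document}
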